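\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}[1]{\llbracket #1\rrbracket}
\newcommand{\Mir}{\mathbf M^{\mathrm{ir}}}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hess}{Hess}

\title[Coarse Lipschitz-volume rigidity]{Coarse Lipschitz-volume rigidity, minimal fillings and length spectra in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

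\begin{abstract}
We show that, in negative curvature, Lipschitz-volume rigidity survives an additive error of explicit size. The same method shows that convex bodies in Hadamard manifolds are the unique minimal fillings of their boundaries among all integral current spaces in an explicit coarse neighbourhood. As applications, we prove the Burns--Katok conjecture, and its volume version, in a $C^0$-neighbourhood of every negatively curved metric, and we show that a marked length spectrum is shared by only finitely many metrics with given curvature bounds. There is no restriction on the dimension or the pinching, and no derivative of the curvature is used.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of main results}
A compact Riemannian manifold is a \emph{minimal filling} if its volume cannot be lowered without lowering the distance between two boundary points. The notion goes back to Gromov \cite{Gro}. Burago and Ivanov conjectured that every simple manifold is a minimal filling, and proved it for metrics that are smoothly close to a Euclidean or hyperbolic one \cite{BI1,BI2}. See \cite{Rua} for the other negatively curved symmetric spaces and \cite{Thin} for thin tubular neighbourhoods. Near a general simple metric, Ivanov \cite{Iva} proved the volume inequality against smoothly close competitors. Basso, Creutz and Soultanis \cite{BCS} admitted singular competitors: they showed that Euclidean convex bodies are the unique minimal fillings among integral current spaces. See also \cite{Jia}.

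Our first result extends the theorem of \cite{BCS} to Hadamard manifolds. We call a map $f$ between metric spaces \emph{$\eps$-short} if
\[
d(f(y),f(y'))\le d(y,y')+\eps\qquad\text{for all }y,y'.
\]
Such a map need not be continuous, and it may contract arbitrarily. Throughout, $n\ge2$ and $\kappa>0$, and $\Mir$ denotes the inscribed Riemannian mass, which for Riemannian manifolds is the volume.

\begin{theorem}\label{thm:fill}
Let $X$ be an $n$-dimensional Hadamard manifold with $-\kappa^2\le K\le0$, and let $C\subset X$ be a convex body with $\diam C\le D$. Let $\iota\colon\partial C\to Y$ be an isometric embedding into an integral current space with $\iota_\#\bb{\partial C}=\bb{\partial Y}$. Suppose that $\iota^{-1}$ extends to an $\eps$-short map $Y\to X$, where
\[
\eps=\frac{\min\{D,\,1/(\kappa^2D)\}}{1600\,n^{3/2}}.
\]
Then $\Mir(\bb Y)\ge\vol(C)$, and equality holds if and only if $\iota$ extends to an isometry $C\to Y$. If $K\le-a^2<0$, the same holds with $\eps=a/(400\,n^{3/2}\kappa^2)$, whatever the size of $C$.
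\end{theorem}

Every map into $C$ is $(\diam C)$-short. Taking $D=1/\kappa$, we see that the hypothesis on $\iota^{-1}$ is automatic when $\kappa\diam C\le1/(1600\,n^{3/2})$. For $X=\R^n$ we may let $\kappa\to0$, which recovers \cite[Theorem 1.1]{BCS}.

The classical Lipschitz-volume rigidity theorem concerns $1$-Lipschitz maps. Our second result allows an additive error. Let $M$ be a closed nonpositively curved $n$-manifold with Anosov geodesic flow, for instance any closed negatively curved manifold. Choose $\kappa$ with $K\ge-\kappa^2$, and a lower bound $a>0$ for the principal curvatures of the horospheres in the universal cover $X$. If $K\le -a^2$, this $a$ will do. Put
\begin{equation}\label{eq:epsM}
\eps_M=\frac{a}{400\,n^{3/2}\kappa^2}.
\end{equation}

\begin{theorem}\label{thm:LV}
Let $M$ be as above and let $Y$ be a closed connected Riemannian $n$-manifold. Let $f\colon Y\to M$ be a continuous map whose lift to the universal covers is $\eps_M$-short. Then $f$ is homotopic to a Lipschitz map $h$ with $\|dh\|^2\le n$ almost everywhere, where $\|\cdot\|$ is the Hilbert--Schmidt norm. If $Y$ and $M$ are oriented, then
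\[
\vol(Y)\ge|\deg f|\,\vol(M),
\]
with equality if and only if $f$ is homotopic to a Riemannian covering.
\end{theorem}

The main application is to the marked length spectrum $\ell_g$, which assigns to each free homotopy class the least length of a loop in it. The Burns--Katok conjecture \cite{BK} states that $\ell_g$ determines a negatively curved metric $g$. Its volume version, due to Croke, Dairbekov and Sharafutdinov \cite{CDS}, states that $\ell_{g'}\ge\ell_g$ implies $\vol(g')\ge\vol(g)$. Both are known for surfaces \cite{Ota1,Cro,CD}, and Hamenst\"adt \cite{Ham} proved rigidity when one metric is locally symmetric. For general $g$, Guillarmou and Lefeuvre \cite{GL} proved both statements by microlocal methods when $g'$ is close to $g$ in $C^N$, with $N$ growing linearly in the dimension. See also \cite{GKL}. We replace $C^N$-closeness by a one-sided $C^0$ bound.

\begin{theorem}\label{thm:MLS}
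Let $(M,g)$ be a closed nonpositively curved manifold with Anosov geodesic flow. There is $\sigma>0$ such that the following hold for every Riemannian metric $g'\le(1+\sigma)^2g$ on $M$.
\begin{enumerate}
\item If $\ell_{g'}\ge\ell_g$, then $\vol(g')\ge\vol(g)$. Equality holds only if $g'$ is isometric to $g$ by a map homotopic to the identity.
\item If $\ell_{g'}=\ell_g$ and $g'$ has no conjugate points, then $g'$ is isometric to $g$ by a map homotopic to the identity.
\end{enumerate}
\end{theorem}

In \cite{GL}, finiteness of isospectral sets is obtained under uniform bounds on all covariant derivatives of the curvature. These bounds can be dropped.

\begin{corollary}\label{cor:finite}
Let $0<a\le\kappa$. Up to isometries respecting the marking, only finitely many closed manifolds with $-\kappa^2\le K\le-a^2$ have any given marked length spectrum.
\end{corollary}

We do not prove the global conjectures. Section~\ref{sec:last} explains what is missing.

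\subsection{Strategy of proof}
Following Burago and Ivanov \cite{BI1,BI2}, we embed $X$ into an $\ell^\infty$ space by distance or Busemann functions and look for a retraction onto $X$ that does not increase $n$-volumes. Their retractions depend on the visual measures, and they need a correction that relies on closeness to a model space. Ours is built differently.

To a function $F$ near $X$ and a unit vector $v$ at $x$ we attach a number $\psi(F,x,v)$, to be thought of as the distance by which $F$ lies ahead of the hyperplane $\exp_x(v^\perp)$. We send $F$ to the point $x$ at which $\int\psi(F,x,v)\,v\,dv=0$. In $\R^n$ this is the formula for the Steiner point. Lipschitz selections of this kind were used for extension problems in \cite{LPS}.

We differentiate this equation while moving $v$ by \emph{parallel transport}. The measure $dv$ then does not vary, and the curvature enters only through the Hessian and the Jacobi fields of the distance function. Nonpositive curvature gives these terms the right sign, as it does in the Pestov identity \cite{CS}. What remains is their anisotropy, which is absorbed by the strict concavity of the square root. The result is a pointwise bound $\|dP\|^2\le n$, valid on a neighbourhood of definite size in the supremum norm.

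\subsection{Organization}
Section~\ref{sec:prelim} collects background, and Section~\ref{sec:P} constructs the retraction. Theorems~\ref{thm:fill} and~\ref{thm:LV} are proved in Sections~\ref{sec:fill} and~\ref{sec:LV}, and the results on length spectra in Section~\ref{sec:MLS}. Section~\ref{sec:last} contains examples and an open question.

\section{Preliminaries}\label{sec:prelim}

\subsection{Averages over the sphere}
We write $dv$ for the uniform probability measure on the unit sphere of an $n$-dimensional Euclidean space. Then $\int\langle Av,v\rangle\,dv=\tr A/n$. For a bounded function $\psi$ on the sphere, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:bessel}
\Big|n\int\psi(v)\,v\,dv\Big|\le\sqrt n\,\sup|\psi|.
\end{equation}

\begin{lemma}\label{lem:sphere}
Let $A=m(I+B)$ be symmetric and positive semidefinite, with $m>0$ and $\tr B=0$. Put $t=\|B\|^2/(n(n+2))$. Then $t<1$, and
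\[
\int\sqrt{\langle Av,v\rangle}\,dv\le\sqrt m\,\Big(1-\frac t{12}\Big),\qquad
\int|Av|\,dv\le m\Big(1+\frac{(n+2)t}{2}\Big).
\]
\end{lemma}

\begin{proof}
The eigenvalues of $I+B$ are nonnegative with sum $n$. So $B\le(n-1)I$ and $\|B\|^2\le n(n-1)$, whence $t<1$. The second inequality follows from $\int|Av|^2\,dv=m^2(1+(n+2)t)$.

For the first, let $q(v)=1+\langle Bv,v\rangle\ge0$. The standard moment formulas for the sphere give $\int q=1$ and
\[
\int(q-1)^2=2t,\qquad\int(q-1)^3=\frac{8\tr B^3}{n(n+2)(n+4)}\le8t.
\]
Since $(1+\sqrt q)^2\le4+2(q-1)$, we get $\int(q-1)^2(1+\sqrt q)^2\le24t$. By Cauchy--Schwarz,
\[
4t^2\le\int(\sqrt q-1)^2\cdot\int(q-1)^2(1+\sqrt q)^2\le\Big(2-2\int\sqrt q\Big)\cdot24t .
\]
Thus $\int\sqrt q\le1-t/12$.
\end{proof}

\subsection{Comparison geometry}
Let $X$ be a Hadamard $n$-manifold with $K\ge-\kappa^2$. For $w\in T_xX$ let $H_w$ be the Hessian at $x$ of $\frac12d(\cdot,\exp_xw)^2$, viewed as a symmetric operator. If $|w|\le\rho$, the Rauch and Hessian comparison theorems give
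\begin{equation}\label{eq:rauch}
|e|\le|(d\exp_x)_we|\le\frac{\sinh\kappa\rho}{\kappa\rho}\,|e|,\qquad I\le H_w\le(\kappa\rho\coth\kappa\rho)\,I.
\end{equation}
If $x(t)$ is a geodesic with $x(0)=x$ and $\dot x(0)=e$, and $w(t)$ is the parallel field along it with $w(0)=w$, then
\begin{equation}\label{eq:jacobi}
\frac d{dt}\Big|_{t=0}\exp_{x(t)}w(t)=(d\exp_x)_w(H_we).
\end{equation}
Indeed, let $z=\exp_xw$. The field $\exp_{x(t)}^{-1}z=-\nabla\frac12d(\cdot,z)^2$ has covariant derivative $-H_we$ at $t=0$, so in a parallel frame $w(t)=\exp_{x(t)}^{-1}z+tH_we+o(t)$.

\subsection{Convex families}

\begin{definition}
Let $\Omega\subset X$ be closed and convex, let $a,\rho>0$, and let $\Omega'$ be the open $2\rho$-neighbourhood of $\Omega$. An \emph{$(a,\rho)$-family on $\Omega$} is a family of $C^2$ functions $b_\xi\colon\Omega'\to\R$, indexed by a compact metrizable space $Z$, such that:
\begin{enumerate}
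\item $b_\xi(x)$ and $\nabla b_\xi(x)$ are continuous in $(\xi,x)$;
\item $|\nabla b_\xi|=1$, and $\Hess b_\xi(e,e)\ge a\,(|e|^2-\langle\nabla b_\xi,e\rangle^2)$ for all $e$;
\item every unit vector at a point $x\in\Omega'$ equals $-\nabla b_\xi(x)$ for some $\xi$;
\item the map $b\colon\Omega'\to\ell^\infty(Z)$, $b(x)(\xi)=b_\xi(x)$, is an isometric embedding.
\end{enumerate}
\end{definition}

\begin{example}\label{ex:bus}
Suppose the horospheres of $X$ have principal curvatures at least $a>0$; necessarily $a\le\kappa$. The Busemann functions, normalized to vanish at a base point $o$, are $C^2$ by \cite{HI}. They form an $(a,\rho)$-family on $\Omega=X$ for every $\rho$, with $Z=\partial_\infty X$. An isometry $\gamma$ of $X$ acts isometrically on $\ell^\infty(Z)$ by $(\gamma F)(\xi)=F(\gamma^{-1}\xi)+b_\xi(\gamma o)$, and $b$ is equivariant.
\end{example}

\begin{example}\label{ex:dist}
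Let $\diam\Omega\le D$ and $\rho\le D/4$, and let $Z$ be the sphere of radius $2D$ about a point of $\Omega$. The functions $b_\xi=d(\xi,\cdot)$ are at most $4D$ on $\Omega'$, so they form a $(1/(4D),\rho)$-family. In both examples, (3) and (4) follow by extending geodesics.
\end{example}

\subsection{Integral current spaces}
We use the currents of \cite{AK} and the conventions of \cite[Section 2]{BCS}. A Lipschitz map $\varphi$ from a Borel subset of $\R^n$ to a metric space has a metric differential $\md\varphi_p$, which is a seminorm, at almost every point $p$ \cite{Kir}. The current of an $n$-dimensional integral current space $Y$ can be written as $\bb Y=\sum_i\varphi_{i\#}\bb{\Theta_i}$, with bi-Lipschitz charts $\varphi_i\colon K_i\to\overline Y$ and integer multiplicities $\Theta_i$, in such a way that
\[
\Mir(\bb Y)=\sum_i\int_{K_i}|\Theta_i|\,\mathrm{Jac}^{\mathrm{ir}}(\md\varphi_i).
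\]
Here $\mathrm{Jac}^{\mathrm{ir}}(s)$ is the volume density of the Euclidean norm whose unit ball is the John ellipsoid of the norm $s$. This \emph{John norm} is at least $s$. When the metric differentials are Euclidean, $\Mir$ equals the usual mass $\mathbf M$.

We need the following special case of Z\"ust's generalization of \cite[Theorem 1.2]{BCS}.

\begin{theorem}[\cite{Zus}]\label{thm:zust}
Let $C$ be a convex body in a Hadamard $n$-manifold, $Y$ an $n$-dimensional integral current space, and $h\colon Y\to C$ a $1$-Lipschitz map with $h_\#\bb Y=\bb C$ that maps $\partial Y$ isometrically onto $\partial C$. If $\mathbf M(\bb Y)\le\vol(C)$, then $h$ is an isometry.
\end{theorem}

We also need the smooth version.

\begin{theorem}[{\cite[Appendix C]{BCG}}]\label{thm:bcg}
A $1$-Lipschitz map $h\colon Y\to M$ between closed connected oriented Riemannian $n$-manifolds with $\vol(Y)=|\deg h|\vol(M)$ is a Riemannian covering.
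\end{theorem}

\subsection{Anosov geodesic flows}
Let $M=\Gamma\backslash X$ be closed and nonpositively curved, with Anosov geodesic flow. Then $X$ is Gromov hyperbolic, and there is $t_0$ such that every stable Jacobi field $J$ orthogonal to a unit speed geodesic satisfies $|J(t_0)|\le|J(0)|/2$; see \cite{Ebe}. As $|J|$ is convex, $|J|'(0)\le-|J(0)|/(2t_0)$. So the horospheres have principal curvatures at least $1/(2t_0)$, and \eqref{eq:epsM} makes sense.

Write $\ell(\gamma)=\inf_xd(x,\gamma x)$ for $\gamma\in\Gamma$. The specification property \cite[Section 18.3]{KH} gives the following.

\begin{lemma}\label{lem:close}
For every $\eta>0$ there is $T>0$ with this property. For all $x,y\in X$ there is $\gamma\in\Gamma\setminus\{1\}$ whose axis passes within $\eta$ of $x$, such that
\[
d(y,\gamma x)\le T,\qquad\ell(\gamma)\ge d(x,y)+d(y,\gamma x)-4\eta .
\]
\end{lemma}

\begin{proof}
By specification, the segment from $x$ to $y$ is $\eta$-shadowed by a closed geodesic that closes up after a further time bounded in terms of $\eta$. Its lift is the axis of some $\gamma$. This axis passes in order through points $x',y',\gamma x'$ with $d(x,x')\le\eta$, $d(y,y')\le\eta$ and $d(y',\gamma x')$ bounded. Now use $\ell(\gamma)=d(x',y')+d(y',\gamma x')$ and the triangle inequality.
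\end{proof}

\section{A retraction with small energy density}\label{sec:P}

Throughout this section $X$ is a Hadamard $n$-manifold with $K\ge-\kappa^2$, and $(b_\xi)_{\xi\in Z}$ is an $(a,\rho)$-family on $\Omega$ with
\[
a\rho\le1,\qquad\kappa\rho\le\frac1{3\sqrt n}.
\]
We set
\[
\tau=\frac1{16n},\qquad\delta=\frac{a\rho^2}7,\qquad\eps_*=\frac\delta{6\sqrt n}=\frac{a\rho^2}{42\sqrt n},
\]
and note that $\cosh\kappa\rho\le1+\tau$ and $\delta\le\rho/7$. Let $N$ be the open $\eps_*$-neighbourhood of $b(\Omega)$ in $\ell^\infty(Z)$.

\begin{proposition}\label{prop:P}
There is a Lipschitz map $P\colon N\to X$ with the following properties.
\begin{enumerate}
\item $P(b(x))=x$ for all $x\in\Omega$.
\item Let $U\subset\R^n$ be open and $\varphi\colon U\to N$ Lipschitz. For almost every $y\in U$ and every Euclidean norm $|\cdot|\ge\md\varphi_y$ on $\R^n$, the differential $L=d(P\circ\varphi)_y$ satisfies $\|L\|^2\le n$ with respect to $|\cdot|$. If $\|L\|^2=n$, then $L$ is an isometry and $\md\varphi_y=|\cdot|$.
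\item In Example~\ref{ex:bus}, $P$ commutes with the isometries of $X$.
\end{enumerate}
\end{proposition}

By the inequality of arithmetic and geometric means, (2) implies $|\det L|\le1$, with equality only if $\|L\|^2=n$.

\subsection{The support function}
For a unit vector $v\in T_xX$ consider the half-ball
\[
Q_v=\{w\in T_xX:\ |w|\le\rho,\ \langle w,v\rangle\le0\}.
\]
For $F\in\ell^\infty(Z)$ and $d(x,\Omega)<\rho$ define
\[
\psi(F,x,v)=\sup_{\xi\in Z}\ \min_{w\in Q_v}\big(b_\xi(\exp_xw)-F(\xi)\big).
\]
This function is $1$-Lipschitz in $F$ and locally Lipschitz in $(x,v)$. Moreover,
\begin{equation}\label{eq:psibound}
|\psi(F,x,v)|\le\|F-b(x)\|_\infty.
\end{equation}
The upper bound follows by taking $w=0$. For the lower bound take $\xi$ with $\nabla b_\xi(x)=-v$. By convexity, $b_\xi(\exp_xw)\ge b_\xi(x)-\langle w,v\rangle\ge b_\xi(x)$ on $Q_v$.

Call a pair $(F,x)$ \emph{admissible} if $d(x,\Omega)\le\delta$ and $\|F-b(x)\|_\infty\le\delta$. The next lemma is the heart of the paper.

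\begin{lemma}\label{lem:key}
Let $(F,x)$ be admissible, let $x(t)=\exp_x(te)$, and let $v(t)$ be a parallel unit field along this geodesic with $v(0)=v$. Then
\[
\limsup_{t\downarrow0}\frac{\psi(F,x(t),v(t))-\psi(F,x,v)}t\le-\langle v,e\rangle+\frac\tau2\big(|e|-\langle v,e\rangle\big).
\]
\end{lemma}

\begin{proof}
For $w\in Q_v$ let $w(t)\in Q_{v(t)}$ be its parallel translate. Put
\[
G_t(\xi,w)=b_\xi(\exp_{x(t)}w(t))-F(\xi),\qquad\psi(t)=\sup_\xi\min_{w\in Q_v}G_t(\xi,w)=\psi(F,x(t),v(t)).
\]
Choose $t_k\downarrow0$ realizing the limit superior. Choose $\xi_k$ with $\min_wG_{t_k}(\xi_k,w)\ge\psi(t_k)-t_k^2$, and let $w_k$ minimize $G_0(\xi_k,\cdot)$. Then
\[
\psi(t_k)-\psi(0)\le G_{t_k}(\xi_k,w_k)-G_0(\xi_k,w_k)+t_k^2.
\]
We may assume that $(\xi_k,w_k)\to(\xi,w)$. The derivative $\partial_tG_t$ does not involve $F$ and is jointly continuous. So by \eqref{eq:jacobi} the limit superior is at most
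\begin{equation}\label{eq:der}
\langle\nabla\beta(w),H_we\rangle,\qquad\text{where }\beta=b_\xi\circ\exp_x .
\end{equation}
By continuity, $w$ minimizes $\beta$ on $Q_v$. Also $G_0(\xi_k,w_k)\to\psi(0)\ge-\delta$ and $F(\xi_k)\ge b_{\xi_k}(x)-\delta$. Therefore
\begin{equation}\label{eq:drop}
\beta(0)-\beta(w)\le2\delta.
\end{equation}

We claim that $|w|<\rho$. Suppose $|w|=\rho$, and let $u(s)=\beta(sw/\rho)$ for $0\le s\le\rho$. The function $u$ is minimal at $s=\rho$, so $u'(\rho)\le0$. It satisfies $u''\ge a(1-u'^2)$, and hence $u'(s)\le-\tanh(a(\rho-s))$. Since $a\rho\le1$, integration gives
\[
\beta(0)-\beta(w)\ge\frac{\log\cosh a\rho}a\ge\frac{a\rho^2}3>2\delta.
\]
This contradicts \eqref{eq:drop}.

Thus the only constraint that can be active at $w$ is $\langle w,v\rangle\le0$, and so $\nabla\beta(w)=-\lambda v$ with $\lambda\ge0$. As $|\nabla b_\xi|=1$, \eqref{eq:rauch} gives $1\le\lambda\le\sinh(\kappa\rho)/(\kappa\rho)$. The symmetric operator $S=\lambda H_w$ therefore satisfies
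\[
I\le S\le(\cosh\kappa\rho)\,I\le(1+\tau)I.
\]
In other words, $S-(1+\tau/2)I$ has operator norm at most $\tau/2$. Hence \eqref{eq:der}, which equals $-\langle v,Se\rangle$, is at most $-(1+\tau/2)\langle v,e\rangle+\tau|e|/2$.
\end{proof}

\subsection{Construction of the retraction}
Define
\[
V(F,x)=n\int\psi(F,x,v)\,v\,dv\ \in T_xX.
\]
By \eqref{eq:bessel} and \eqref{eq:psibound},
\begin{equation}\label{eq:V}
|V(F,x)|\le\sqrt n\,\|F-b(x)\|_\infty,\qquad|V(F,x)-V(F',x)|\le\sqrt n\,\|F-F'\|_\infty.
\end{equation}

\begin{lemma}\label{lem:mono}
Let $x\colon[0,l]\to X$ be a unit speed geodesic such that all pairs $(F,x(t))$ are admissible. Then
\[
\langle V(F,x(l)),\dot x(l)\rangle\le\langle V(F,x(0)),\dot x(0)\rangle-l/2.
\]
\end{lemma}

\begin{proof}
Identify the tangent spaces along $x$ by parallel transport and write $e=\dot x$. For fixed $v$ the function $t\mapsto\psi(F,x(t),v)$ is Lipschitz. Wherever it is differentiable, Lemma~\ref{lem:key} applied to the vector $\langle v,e\rangle e$ gives
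\[
\langle v,e\rangle\,\frac d{dt}\psi(F,x(t),v)\le-\langle v,e\rangle^2+\frac\tau2|\langle v,e\rangle|.
\]
Multiply by $n$ and integrate over $v$. The right side becomes at most $-1+\tau\sqrt n/2\le-1/2$. Now integrate over $t$.
\end{proof}

Let $F\in N$, and call $x_0\in\Omega$ a \emph{centre} of $F$ if $\|F-b(x_0)\|_\infty<\eps_*$. For $x$ in the convex ball $B(x_0,5\sqrt n\,\eps_*)$ the pair $(F,x)$ is admissible, because $(1+5\sqrt n)\eps_*\le\delta$. By Lemma~\ref{lem:mono}, $V(F,\cdot)$ has at most one zero in this ball. By the same lemma and \eqref{eq:V}, it points strictly inwards along the boundary of $B(x_0,2\sqrt n\,\eps_*)$. By Brouwer's theorem it has a zero in this smaller ball, which we call $P(F)$. Two centres of $F$ are less than $2\eps_*$ apart, so $P(F)$ does not depend on the centre. The pair $(F,P(F))$ is admissible.

\begin{proof}[Proof of Proposition~\ref{prop:P}]
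Property (1) follows from \eqref{eq:V}. For (3), note that $\psi$ is invariant under the simultaneous action of an isometry on $F$, $x$ and $v$.

Next we check that $P$ is Lipschitz. Let $F,F'\in N$ have centres $x_0,x_0'$. If $\|F-F'\|_\infty\le\eps_*$, then $d(x_0,x_0')\le3\eps_*$, so $P(F')\in B(x_0,5\sqrt n\,\eps_*)$. Lemma~\ref{lem:mono} and \eqref{eq:V} give
\[
\tfrac12\,d(P(F),P(F'))\le|V(F,P(F'))|\le\sqrt n\,\|F-F'\|_\infty.
\]
If $\|F-F'\|_\infty\ge\eps_*$, then
\[
d(P(F),P(F'))\le(4\sqrt n+2)\eps_*+\|F-F'\|_\infty\le7\sqrt n\,\|F-F'\|_\infty.
\]

It remains to prove (2). Put $h=P\circ\varphi$, and fix a smooth orthonormal frame $E$ on $X$. The function $(y,\omega)\mapsto\psi(\varphi(y),h(y),E\omega)$ is locally Lipschitz on $U\times S^{n-1}$. By the theorems of Rademacher, Kirchheim and Fubini, for almost every $y$ the following hold: $h$ is differentiable at $y$, the metric differential $\md\varphi_y$ exists, and this function is differentiable at $(y,\omega)$ for almost every $\omega$. Fix such a $y$, and put $x=h(y)$ and $L=dh_y$.

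For a unit vector $v\in T_xX$, let $v(y')$ be its parallel translate along the geodesic from $x$ to $h(y')$. For almost every $v$, the function $y'\mapsto\psi(\varphi(y'),h(y'),v(y'))$ has a differential $\theta_v\colon\R^n\to\R$ at $y$. Parallel transport preserves $dv$, so the identity $V(\varphi(y'),h(y'))=0$ and dominated convergence yield
\begin{equation}\label{eq:zero}
\int\theta_v(p)\,v\,dv=0\qquad\text{for all }p\in\R^n.
\end{equation}
Since $\psi$ is $1$-Lipschitz in $F$, Lemma~\ref{lem:key} gives, for all $p\in\R^n$,
\begin{equation}\label{eq:theta}
\theta_v(p)\le\md\varphi_y(p)-\langle v,Lp\rangle+\frac\tau2\big(|Lp|-\langle v,Lp\rangle\big).
\end{equation}

Now let $|\cdot|\ge\md\varphi_y$ be a Euclidean norm, with orthonormal basis $(p_j)$. Let $L^*$ be the corresponding adjoint, and put $A=LL^*$. Pair \eqref{eq:zero} for $p=p_j$ with $Lp_j$ and sum over $j$. This gives $\int\theta_v(L^*v)\,dv=0$. Using \eqref{eq:theta} with $p=L^*v$, we obtain
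\begin{equation}\label{eq:main}
\int\langle Av,v\rangle\,dv\le\int\md\varphi_y(L^*v)\,dv+\frac\tau2\int\big(|Av|-\langle Av,v\rangle\big)\,dv.
\end{equation}

We may assume that $m=\tr A/n=\|L\|^2/n$ is positive. We have $\md\varphi_y(L^*v)\le|L^*v|=\sqrt{\langle Av,v\rangle}$ and $\tau(n+2)\le1/8$. So Lemma~\ref{lem:sphere} turns \eqref{eq:main} into
\[
m\Big(1-\frac t{32}\Big)\le\sqrt m\,\Big(1-\frac t{12}\Big),\qquad0\le t<1.
\]
Hence $m\le1$. If $m=1$, then $t=0$, so $A=I$ and $L$ is an isometry. In that case \eqref{eq:main} reads $1\le\int\md\varphi_y(L^*v)\,dv$, which forces $\md\varphi_y=|\cdot|$.
\end{proof}

\section{Proof of Theorem~\ref{thm:fill}}\label{sec:fill}

\subsection{The lower bound}
To prove the first statement we may increase $\kappa$ so that $\kappa\ge1/D$; this does not change $\eps$. Take $\rho=1/(3\sqrt n\,\kappa)\le D/4$ and the family of Example~\ref{ex:dist} on $\Omega=C$. Then $\eps_*=1/(1512\,n^{3/2}\kappa^2D)>\eps$. For the second statement take $\rho=1/(3\sqrt n\,\kappa)$ and the family of Example~\ref{ex:bus}. Then
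\begin{equation}\label{eq:378}
\eps_*=\frac a{378\,n^{3/2}\kappa^2}>\frac a{400\,n^{3/2}\kappa^2}.
\end{equation}

Let $f$ be the $\eps$-short extension of $\iota^{-1}$. Composing with the nearest point projection onto $C$, we may assume that $f(Y)\subset C$. Define $\Phi\colon Y\to\ell^\infty(Z)$ by
\[
\Phi(y)(\xi)=\max\Big\{\inf_{y'\in Y}\big(b_\xi(f(y'))+d(y,y')\big),\ \sup_{p\in\partial C}\big(b_\xi(p)-d(y,\iota(p))\big)\Big\}.
\]
This map is $1$-Lipschitz. Because $f$ is $\eps$-short, the infimum lies between $b_\xi(f(y))-\eps$ and $b_\xi(f(y))$, and the supremum is at most $b_\xi(f(y))+\eps$. So $\|\Phi(y)-b(f(y))\|_\infty\le\eps$, and $\Phi$ extends to a map $\overline Y\to N$. At $y=\iota(p)$ the supremum equals $b_\xi(p)$, so $\Phi\circ\iota=b$ on $\partial C$.

Let $h=P\circ\Phi$. It is Lipschitz, has bounded image, and satisfies $h\circ\iota=\mathrm{id}_{\partial C}$. Hence $\partial h_\#\bb Y=\bb{\partial C}$. As $X$ is diffeomorphic to $\R^n$, the constancy theorem gives $h_\#\bb Y=\bb C$.

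For each chart $\varphi_i\colon K_i\to\overline Y$, extend $\Phi\circ\varphi_i$ to a Lipschitz map $\R^n\to\ell^\infty(Z)$. The extension maps a neighbourhood of $K_i$ into $N$. At almost every point of $K_i$ its metric differential is at most $\md\varphi_i$, hence at most the John norm of $\md\varphi_i$. Proposition~\ref{prop:P} gives $|\det d(h\circ\varphi_i)|\le\mathrm{Jac}^{\mathrm{ir}}(\md\varphi_i)$ almost everywhere. Therefore
\begin{equation}\label{eq:mass}
\vol(C)=\mathbf M(h_\#\bb Y)\le\sum_i\int_{K_i}|\Theta_i|\,|\det d(h\circ\varphi_i)|\le\Mir(\bb Y).
\end{equation}

\subsection{Rigidity}
Suppose that equality holds in \eqref{eq:mass}. By the equality case of Proposition~\ref{prop:P}(2), at almost every point where $\Theta_i\neq0$ the norm $\md\varphi_i$ is Euclidean and equals $|d(h\circ\varphi_i)(\cdot)|$. Consider the metric
\[
d'(y,y')=\max\{d(y,y'),\,d(h(y),h(y'))\}
\]
on $Y$. It is bi-Lipschitz equivalent to $d$, has the same metric differentials almost everywhere, and agrees with $d$ on $\iota(\partial C)$. So $(Y,d')$ is an integral current space of mass $\vol(C)$, on which $h$ is $1$-Lipschitz. A mass preserving $1$-Lipschitz map sends the support of a current into the support of its image \cite[Lemma 3.1]{BCS}. Hence $h(Y)\subset C$, and by Theorem~\ref{thm:zust} the map $h\colon(Y,d')\to C$ is an isometry.

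Its inverse $C\to(Y,d)$ is therefore a $1$-Lipschitz bijection that extends $\iota$. Any two points of $C$ lie on a geodesic segment with endpoints in $\partial C$. Since $\iota$ preserves the distance between these endpoints, $h^{-1}$ is isometric on the segment. Thus $h^{-1}$ is an isometry.

Conversely, if $\iota$ extends to an isometry $C\to Y$, this isometry carries $\bb C$ to $\bb Y$ by the constancy theorem, and equality holds. \qed

\section{Proof of Theorem~\ref{thm:LV}}\label{sec:LV}

We first record a version for maps that need not be continuous.

\begin{lemma}\label{lem:equiv}
Let $M=\Gamma\backslash X$ and $Y$ be as in Theorem~\ref{thm:LV}. Let $f\colon\widetilde Y\to X$ be $\eps_M$-short and equivariant under a homomorphism $\pi_1(Y)\to\Gamma$. Then there is an equivariant Lipschitz map $h\colon\widetilde Y\to X$ with $\|dh\|^2\le n$ almost everywhere. At almost every point of equality, $dh$ is an isometry.
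\end{lemma}

\begin{proof}
Use Example~\ref{ex:bus} with $\rho=1/(3\sqrt n\,\kappa)$, so that $\eps_*>\eps_M$ by \eqref{eq:378}. The map
\[
\Phi(y)(\xi)=\inf_{y'\in\widetilde Y}\big(b_\xi(f(y'))+d(y,y')\big)
\]
is $1$-Lipschitz and equivariant, and $\|\Phi(y)-b(f(y))\|_\infty\le\eps_M$. Put $h=P\circ\Phi$, and apply Proposition~\ref{prop:P} in charts, with $|\cdot|$ the Riemannian norm of $\widetilde Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LV}]
Apply Lemma~\ref{lem:equiv} to the lift of $f$. The resulting map descends to $h\colon Y\to M$, and the geodesic homotopy shows that $h$ is homotopic to $f$. Since $|\det dh|\le1$ almost everywhere,
\[
|\deg f|\vol(M)\le\int_Y|\det dh|\le\vol(Y).
\]
If equality holds, then $dh$ is an isometry almost everywhere, so $h$ is $1$-Lipschitz. By Theorem~\ref{thm:bcg} it is a Riemannian covering. The converse is clear.
\end{proof}

\section{The marked length spectrum}\label{sec:MLS}

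\subsection{Equal spectra}
The next proposition needs no comparison of volumes. Its averaging argument is that of Croke and Fathi \cite{CF}.

\begin{proposition}\label{prop:equal}
Let $M=\Gamma\backslash X$ be as in Theorem~\ref{thm:LV}. Let $Y=\Gamma\backslash\widetilde Y$ be a closed $n$-manifold without conjugate points that has the same marked length spectrum as $M$. If there is a $\Gamma$-equivariant $\eps_M$-short map $\widetilde Y\to X$, then there is a $\Gamma$-equivariant isometry $\widetilde Y\to X$.
\end{proposition}

\begin{proof}
Let $h$ be given by Lemma~\ref{lem:equiv}. It is an equivariant quasi-isometry. We claim that for some constant $c$,
\begin{equation}\label{eq:coarse}
d(h(y),h(y'))\ge d(y,y')-c\qquad\text{for all }y,y'\in\widetilde Y.
\end{equation}
Choose $\gamma$ by applying Lemma~\ref{lem:close} to $h(y)$ and $h(y')$ with $\eta=1$. Below, $c_1,\dots,c_4$ do not depend on $y$ and $y'$. Since $d(h(y'),h(\gamma y))\le T$, we have $d(y',\gamma y)\le c_1$. As $Y$ has no conjugate points, a shortest loop in the class of $\gamma$ lifts to a minimizing line in $\widetilde Y$, which $\gamma$ translates by $\ell(\gamma)$. By the Morse lemma, the image of this line under $h$ is at uniformly bounded Hausdorff distance from the axis of $\gamma$ in $X$. So the line passes within $c_2$ of $y$. It follows that
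\[
d(y,y')\le d(y,\gamma y)+c_1\le\ell(\gamma)+c_3\le d(h(y),h(y'))+c_4,
\]
which is \eqref{eq:coarse}.

Let $\mu$ be the Liouville probability measure on the unit tangent bundle of $Y$. Let $c_v$ be a lift to $\widetilde Y$ of the geodesic with initial vector $v$; it is minimizing. For almost every $v$, \eqref{eq:coarse} gives $s-c\le\int_0^s|dh(\dot c_v(t))|\,dt$ for all $s>0$. Integrating over $v$ and letting $s\to\infty$, we get
\[
1\le\int|dh(v)|\,d\mu\le\Big(\int|dh(v)|^2\,d\mu\Big)^{1/2}\le1,
\]
where the last step uses $\|dh\|^2\le n$. So $dh$ is an isometry almost everywhere, and $h$ is $1$-Lipschitz.

Now let $\Delta_s(v)=s-d(h(c_v(0)),h(c_v(s)))$, so that $0\le\Delta_s\le c$. By the triangle inequality and the invariance of $\mu$,
\[
k\int\Delta_s\,d\mu\le\int\Delta_{ks}\,d\mu\le c\qquad\text{for every }k\in\mathbb N.
\]
Since $\Delta_s$ is continuous, it vanishes identically. Thus $h$ is an isometric embedding. Its image is closed, and it is open by invariance of domain, so $h$ is an isometry.
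\end{proof}

\subsection{Proof of Theorem~\ref{thm:MLS}}
Let $T$ be given by Lemma~\ref{lem:close} for $\eta=\eps_M/8$, and put $\sigma=\eps_M/(2T)$. Write $d$ and $d'$ for the distances of the lifted metrics $g$ and $g'$ on $X$, so that $d'\le(1+\sigma)d$. Assume that $\ell_{g'}\ge\ell_g$. Given $x,y\in X$, choose $\gamma$ as in Lemma~\ref{lem:close}. Then
\[
d(x,y)+d(y,\gamma x)-4\eta\le\ell_g(\gamma)\le\ell_{g'}(\gamma)\le d'(x,y)+(1+\sigma)\,d(y,\gamma x).
\]
Hence $d(x,y)\le d'(x,y)+4\eta+\sigma T=d'(x,y)+\eps_M$. That is, the identity $(X,d')\to(X,d)$ is $\eps_M$-short.

Part (2) now follows from Proposition~\ref{prop:equal}. Part (1) follows from Theorem~\ref{thm:LV} when $M$ is orientable. Otherwise, lift the map $h$ of that theorem to the orientation cover and argue there. In the equality case $h$ is a Riemannian covering that induces an isomorphism of fundamental groups, so it is an isometry. \qed

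\subsection{Proof of Corollary~\ref{cor:finite}}
After scaling, $a=1$. Let $M_i=\Gamma\backslash X_i$, $i\in\mathbb N$, have curvature in $[-\kappa^2,-1]$ and the same marked length spectrum. They are aspherical with the same fundamental group, so they have the same dimension $n$. It suffices to find $i\neq j$ for which $X_i$ and $X_j$ are equivariantly isometric.

By a theorem of Otal \cite{Ota2}, the equivariant boundary maps $\partial_\infty X_i\to\partial_\infty X_1$ preserve cross-ratios. Biswas \cite{Bis} associates to the cross-ratio on the boundary of a proper geodesically complete $\mathrm{CAT}(-1)$ space a proper metric space $\mathcal M$. The original space embeds in $\mathcal M$ canonically and isometrically, with $\frac12\log2$-dense image. So all the $X_i$ embed isometrically and equivariantly in one space $\mathcal M$, and $\Gamma\backslash\mathcal M$ is compact.

Put $\eps=1/(400\,n^{3/2}\kappa^2)$. The closed subsets of $\Gamma\backslash\mathcal M$ form a compact space under the Hausdorff distance. So there are $i\ne j$ such that $X_i$ and $X_j$ are at Hausdorff distance less than $\eps/2$ in $\mathcal M$. Since $\Gamma$ acts freely on $X_j$, we can choose an equivariant map $X_j\to X_i$ that moves each point by at most $\eps/2$. This map is $\eps$-short, and Proposition~\ref{prop:equal} applies. \qed

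\section{Counterexamples and open questions}\label{sec:last}

Theorem~\ref{thm:LV} fails for general targets, however small the error. If $Y$ is the round sphere of radius $1-\eps/\pi$, then the dilation $Y\to S^n$ is $\eps$-short and has degree one, but $\vol(Y)<\vol(S^n)$.

The retraction of Proposition~\ref{prop:P} cannot be made $1$-Lipschitz, even for $X=\R^n$. Let $x_1,x_2,x_3$ be the vertices of an equilateral triangle of side $2r$, with $r$ small. The function $F=r+\min_ib(x_i)$ is within $r$ of each $b(x_i)$, while no point of $\R^n$ is within $r$ of each $x_i$. So our results cannot be obtained by first extending to a $1$-Lipschitz map and then applying Theorem~\ref{thm:zust} or Theorem~\ref{thm:bcg}.

\begin{question}
Does Lemma~\ref{lem:equiv} hold for $\eps$-short maps with $\eps$ arbitrarily large?
\end{question}

A positive answer would give the Burns--Katok conjecture, by the proof of Proposition~\ref{prop:equal}. Indeed, the space $\mathcal M$ above provides an equivariant $(\log2)$-short map between the universal covers of any two manifolds with $K\le-1$ and the same marked length spectrum. Our threshold in this normalization is $1/(400\,n^{3/2}\kappa^2)$, and we have not tried to optimize it. The lower bound $S\ge I$ in Lemma~\ref{lem:key} holds for half-balls of any size. Smallness is needed only to keep $S$ close to a multiple of the identity, and we do not know how to remove this restriction.

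\end{document}
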